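\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Eout}{\mathcal E_{\mathrm{out}}}
\newcommand{\Ein}{\mathcal E_{\mathrm{in}}}
\newcommand{\Xout}{X_{\mathrm{out}}}
\newcommand{\Xin}{X_{\mathrm{in}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Spectral determination of shells with a small cavity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Faber--Krahn theorem, a ball is determined among all open sets by its volume and its first Dirichlet eigenvalue. We show that, in every dimension $n\ge3$, a spherical shell with a sufficiently small cavity is determined among all open sets by its volume and three Dirichlet eigenvalues. In $\R^3$ these are the first, the fourth and the ninth. More precisely, an open set for which none of these four numbers exceeds that of the shell is a translate of the shell, up to a set of zero capacity. It follows that these shells are determined by their Dirichlet spectrum, with no assumption on the regularity, topology or symmetry of the competitor. The proof combines an exact form of Hadamard's variation formula, valid for arbitrary open sets, with a blow-up at each boundary sphere.
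\end{abstract}

\maketitle

\section{Introduction}

Kac \cite{Kac} asked whether a Euclidean domain can be recovered from its Dirichlet eigenvalues. In general it cannot \cite{Urakawa,GWW}, and the problem becomes that of finding the domains which can. The ball is one, by the Faber--Krahn inequality, and the union of two equal disjoint balls is determined up to their position by the Krahn--Szeg\H o inequality; see \cite{Henrot}. In the plane, Watanabe \cite{Watanabe} found ovals which are determined among smooth domains, and Hezari and Zelditch \cite{HZ22} proved the same for ellipses of small eccentricity.

Less is known for $n\ge3$. Hezari and Zelditch \cite{HZ10} proved determination within a class of nondegenerate analytic domains having the symmetries of an ellipsoid. As far as we know, the ball is the only connected domain in these dimensions that has been shown in the literature to be determined among all domains, or even among all smooth ones. Results that use finitely many eigenvalues typically compare members of a fixed family, such as triangles \cite{CD} or ellipses \cite{LZ}.

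After the ball, the simplest candidate is the spherical shell. Among domains bounded by two spheres of given radii, it is the unique maximizer of the first eigenvalue \cite{HKK} and of the second \cite{EK}. For a smooth domain in $\R^3$, the constant term of the heat trace combines $\int(\kappa_1-\kappa_2)^2$, where $\kappa_i$ are the principal curvatures, with the Euler characteristic \cite{BG}. It therefore recognizes round boundary components once the smoothness and the topology of the competitor are granted, but neither of these is known to be audible. For the Steklov spectrum, planar annuli were recently shown to be determined among smooth planar domains \cite{JW}. This paper settles the Dirichlet problem for shells whose cavity is small.

For an open set $\Omega\subset\R^n$ of finite volume $|\Omega|$, let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ be the eigenvalues of the Laplacian with form domain $H^1_0(\Omega)$, repeated according to multiplicity. Put
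\[
S_r=\{x\in\R^n:\ r<|x|<1\},\qquad N=\frac{n(n+3)}2 .
\]
Our main theorem is a Faber--Krahn theorem for $S_r$.

\begin{theorem}\label{thm:main}
For every $n\ge3$ there is $r_0>0$ with the following property. Let $0<r<r_0$, and let $\Omega\subset\R^n$ be an open set such that
\begin{equation}\label{eq:hyp}
|\Omega|\le|S_r|,\qquad \lambda_j(\Omega)\le\lambda_j(S_r)\quad\text{for } j=1,\ n+1,\ N .
\end{equation}
Then, after a translation, $\Omega\subset S_r$ and $S_r\setminus\Omega$ has zero capacity.
\end{theorem}

\begin{remark} We note the following about the statement.
\begin{itemize}
\item The set $\Omega$ need not be bounded or connected, and its boundary is arbitrary. Removing a closed set of zero capacity does not change $H^1_0$, so the conclusion cannot be strengthened.
\item The volume cannot be replaced by finitely many further eigenvalues, since these are unchanged when a tiny disjoint ball is adjoined.
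\item The number $r_0$ comes from a compactness argument and is not explicit. We do not settle the problem for large cavities, or for $n=2$, where the coercivity in \eqref{eq:innercoercive} is lost.
\end{itemize}
\end{remark}

\subsection{Inverse spectral applications}

The answer to Kac's question for these shells follows at once.

\begin{theorem}\label{thm:kac}
Let $n\ge3$ and $0<r<r_0$. Suppose that the Dirichlet Laplacian of an open set $\Omega\subset\R^n$ has the same spectrum as that of $S_r$, multiplicities included. Then $\Omega$ is a translate of $S_r$, up to a set of zero capacity.
\end{theorem}

\begin{proof}
If $\Omega'\subset\Omega$ is a finite union of disjoint open cubes, then $\lambda_j(\Omega')\ge\lambda_j(S_r)$ for all $j$. Weyl's law for $\Omega'$ and $S_r$ gives $|\Omega'|\le|S_r|$. Hence $|\Omega|\le|S_r|$, and Theorem \ref{thm:main} applies.
\end{proof}

Theorem \ref{thm:main} also says that $S_r$ is the only minimizer of $\max_{j\le N}\lambda_j(\Omega)/\lambda_j(S_r)$ among open sets of volume at most $|S_r|$. So the optimal set for a monotone spectral functional, of the kind studied by Buttazzo and Dal Maso \cite{BD}, can have a cavity in every dimension $n\ge3$.

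\subsection{Plan of the paper}

By Hadamard's formula, the first variation of a cluster of eigenvalues is governed by the sum of the squared normal derivatives of its eigenfunctions. On a shell this sum is constant on each boundary sphere. When $r$ is small, the first three clusters can be given positive weights so that the weighted sum equals $1$ on both spheres. The shell is then critical for a weighted sum of eigenvalues plus the volume. In Section \ref{sec:var} we express the difference between the values of this functional on $\Omega$ and on $S_r$ by an exact identity.

Such functionals lead to vector-valued versions of the free boundary problem of Alt and Caffarelli \cite{AC}; see \cite{MTV,KL}. The closest earlier work is that of Bucur, Lamboley, Nahon and Prunier \cite{BLNP}, who build on \cite{BDV} and use free boundary regularity to show that the ball minimizes a class of perturbed spectral functionals. Here we avoid regularity theory. We divide the difference of the eigenfunctions by the square root of an excess and pass to the limit, in the spirit of the linearization in \cite{AC}. Section \ref{sec:layer} extracts a boundary displacement from this limit by working on one ray at a time.

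Section \ref{sec:outer} treats the outer sphere, where the limit is the second variation of the first three clusters at the ball. For other computations of this type, see \cite{Berger,BLNP,Baur,DZ}. In Section \ref{sec:cavity} we show that $\Omega$ has a cavity which is asymptotically round and concentric. Section \ref{sec:inner} treats the inner sphere and completes the proof.

\section{The variation formula}\label{sec:var}

\subsection{The eigenfunctions of the shell}

Write $B_t$ for the ball of radius $t$ about the origin, $B=B_1$, $\Sigma=\partial B$, $S=S_r$, and $x=t\theta$ with $\theta\in\Sigma$. Let $\nu=n/2-1$ and $2^*=2n/(n-2)$. Let $\Pi_m$ be the projection of $L^2(\Sigma)$ onto the spherical harmonics of degree $m$, let $d_m$ be its rank, and write $f_m=\Pi_mf$. Let $Y_l:\Sigma\to\R^{d_l}$ list an orthogonal basis of harmonics of degree $l$ with equal norms, scaled so that $|Y_l|=1$. We take $Y_0=1$ and $Y_1=\theta$.

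Let $\mathrm j_{\alpha,i}$ be the $i$th positive zero of the Bessel function $J_\alpha$, and let $k_l=\mathrm j_{\nu+l,1}$. At $\mathrm j_{\nu,2}$ the function $J_{\nu+1}$ is negative, hence so is $J_{\nu+2}$ by the three-term recurrence. Thus $k_2<\mathrm j_{\nu,2}$. The three lowest distinct eigenvalues of $B$ are therefore $k_0^2<k_1^2<k_2^2$, with multiplicities $d_0,d_1,d_2$, and $d_0+d_1+d_2=N$.

A point has zero capacity, so the eigenvalues of $S$ tend to those of $B$ as $r\to0$. For small $r$ the first $N$ of them are numbers $\mu_l\to k_l^2$, $l=0,1,2$, with multiplicities $d_l$. We collect the corresponding orthonormal eigenfunctions, extended by zero, into vectors
\[
\varphi_l=R_l(t)Y_l(\theta),\qquad R_l>0\ \text{ on }(r,1).
\]
Let $\varphi^0_l=R_l^0Y_l$ be the same objects for $B$, and define $b_l>0$ by $R^0_l(t)\sim b_lt^l$ as $t\to0$.

The function $R_l$ is the combination vanishing at $r$ of the two Bessel solutions of the radial equation, which behave like $t^l$ and $t^{2-n-l}$ at $0$. Consequently, as $r\to0$,
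\begin{equation}\label{eq:profiles}
R_l\to R^0_l\ \text{ in }C^\infty_{\rm loc}(0,1],\qquad r^{-l}R_l(rt)\to b_l\,(t^l-t^{2-n-l})\ \text{ in }C^\infty_{\rm loc}[1,\infty).
\end{equation}
For $0<a<1/4$ put $S^a=\{(1+a)r<|x|<1-a\}$. The same representation gives, uniformly for small $r$,
\begin{equation}\label{eq:bounds}
r|\nabla\varphi_0|+|\nabla\varphi_1|+|\nabla\varphi_2|\le C\ \text{ in }S,\qquad |\varphi_1(x)|\ge c_a|x|\ \text{ in }S^a,
\end{equation}
with $c_a>0$. Green's formula reads $(\mu_0-k_0^2)\int\varphi_0\varphi_0^0=|\Sigma|r^{n-1}R_0'(r)R^0_0(r)$. This yields the classical small-hole asymptotics (cf.\ \cite{Ozawa})
\begin{equation}\label{eq:ozawa}
\mu_0-k_0^2=(1+o(1))\,(n-2)|\Sigma|\,b_0^2\,r^{n-2}.
\end{equation}

\subsection{Convergence to the ball}

For the rest of the paper we fix a sequence of radii $r\to0$ and of open sets $\Omega$ satisfying \eqref{eq:hyp}. It suffices to prove that the conclusion of Theorem \ref{thm:main} holds for some member of every such sequence. We omit the index and pass to subsequences freely. By the multiplicities above, \eqref{eq:hyp} implies $\lambda_j(\Omega)\le\lambda_j(S)$ for all $j\le N$.

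The quantitative Faber--Krahn inequality \cite{BDV} states that, for every open set of finite volume,
\[
|\Omega|^{2/n}\lambda_1(\Omega)-|B|^{2/n}k_0^2\ \ge\ c_n\inf\big\{|\Omega\sd B'|^2/|\Omega|^2:\ B'\text{ a ball},\ |B'|=|\Omega|\big\}.
\]
So $|\Omega|\to|B|$, and after translations $|\Omega\sd B|\to0$. Fix a field $\psi(x)=\psi_0(|x|)x$ with $\psi_0\in C_c^\infty(1/2,2)$ and $\psi_0(1)=1$. The maps $y\mapsto\int_{\Omega+y}\psi$ converge uniformly to $y\mapsto\int_{B+y}\psi$, which vanishes at $0$ and has derivative $|B|I$ there. By degree theory, a further translation tending to zero achieves
\begin{equation}\label{eq:center}
\int_\Omega\psi=0 .
\end{equation}

The first $N$ orthonormal eigenfunctions of $\Omega$ are bounded in $H^1(\R^n)$. By the Sobolev inequality their $L^2$ norms outside $B$ tend to zero. They therefore converge in $L^2$ to orthonormal elements of $H^1_0(B)$, and the $j$th limit has Dirichlet integral at most $\lambda_j(B)$. By induction on $j$, it is an eigenfunction for $\lambda_j(B)$. Hence $\lambda_j(\Omega)\to\lambda_j(B)$ for $j\le N$, and the convergence holds in $H^1$.

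Group these eigenfunctions into vectors $u_l\in H^1_0(\Omega;\R^{d_l})$, $l=0,1,2$. Multiply each $u_l$ by an orthogonal matrix so that $\int u_l\varphi_l^{T}$ is symmetric and nonnegative. Then $u_l\to\varphi_l^0$ in $H^1(\R^n)$, and $u_0\ge0$ because $\lambda_1(\Omega)$ is eventually simple. We have $-\Delta u_l=M_lu_l$ in $\Omega$ for a symmetric matrix $M_l\le\mu_lI$. Put
\[
z_l=u_l-\varphi_l,\qquad D_l=\tr(\mu_lI-M_l)\ge0,\qquad V=|S|-|\Omega|\ge0 .
\]
Then $\|z_l\|_2$, $D_l$ and $V$ tend to zero, and orthonormality gives
\begin{equation}\label{eq:orth}
2\int z_l\varphi_l^T=-\int z_lz_l^T .
\end{equation}

\subsection{An exact identity}

We extend $\nabla\varphi_l$ from $S$ to $\R^n$ by a radial field with the same flux. Fix a smooth function $\chi$ equal to $0$ on $[0,1/2]$ and to $1$ on $[3/4,1]$, and set
\[
P_l=\begin{cases}
\chi(t/r)\,R_l'(r)\,(t/r)^{1-n}\,Y_l\otimes\theta,& t<r,\\
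\nabla\varphi_l,& r<t<1,\\
R_l'(1)\,t^{1-n}\,Y_l\otimes\theta,& t>1.
\end{cases}
\]

\begin{lemma}\label{lem:identity}
For $l=0,1,2$,
\begin{equation}\label{eq:hadamard}
\int_\Omega|\nabla u_l-P_l|^2+D_l=\mu_l\|z_l\|_2^2+\int(\one_\Omega-\one_S)|P_l|^2+2\int_{B_r}u_l\cdot\dv P_l .
\end{equation}
\end{lemma}

\begin{proof}
The radial component of $P_l$ is continuous across both spheres. Its divergence is $-\mu_l\varphi_l$ outside $B_r$. Therefore
\[
\int\nabla u_l\cdot P_l=\mu_l\int u_l\cdot\varphi_l-\int_{B_r}u_l\cdot\dv P_l .
\]
Expand the square in \eqref{eq:hadamard}, and use $\int|\nabla u_l|^2=\mu_l\|u_l\|_2^2-D_l$ and $\int_S|P_l|^2=\mu_l\|\varphi_l\|^2_2$.
\end{proof}

For a small smooth deformation of $S$, the terms of first order in \eqref{eq:hadamard} are $D_l$ and $\int(\one_\Omega-\one_S)|P_l|^2$. Equating them gives Hadamard's formula.

We now choose weights $w_l\ge0$. Fix $w_1>0$, independent of $r$, so small that
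\[
\beta:=nb_1w_1<1,\qquad w_1|(R_1^0)'(1)|<1 .
\]
Consider the two equations
\begin{equation}\label{eq:weights}
\sum_lw_l^2R_l'(1)^2=1,\qquad \sum_lw_l^2R_l'(r)^2=1 .
\end{equation}
We will use two choices of the remaining weights.
\begin{itemize}
\item[(A)] Take $w_0=0$, and choose $w_2>0$ so that the first equation holds.
\item[(B)] Choose $w_0,w_2>0$ so that both equations hold.
\end{itemize}
By \eqref{eq:profiles} we have $rR_0'(r)\to(n-2)b_0$, $w_1R_1'(r)\to\beta$ and $R_2'(r)\to0$. So \eqref{eq:weights}, as a linear system for $(w_2^2,w_0^2/r^2)$, tends to a diagonal system with a positive solution. Thus (B) is possible for small $r$, with $w_0=O(r)$. In both cases the limits $\sigma_l=\lim w_l|R_l'(1)|$ satisfy
\[
\sigma_0=0,\qquad \sigma_1,\sigma_2>0,\qquad\sigma_1^2+\sigma_2^2=1 .
\]

Form the $\R^N$-valued functions $U=(w_lu_l)_l$, $\Phi=(w_l\varphi_l)_l$ and $Z=(Z_l)_l=U-\Phi$, and the field $P=(w_lP_l)_l$. By \eqref{eq:bounds}, $|P|\le C$ everywhere and $|\dv P|\le C/r$ in $B_r$. The function $|P|^2$ is radial. At $t_0\in\{r,1\}$ we have $R_l=0$ and $R_l''=-(n-1)R_l'/t_0$. Hence, on both sides of the sphere $t=t_0$ and uniformly in $r$,
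\begin{equation}\label{eq:taylor}
|P|^2(t)=|P|^2(t_0)\big(1-2(n-1)(t/t_0-1)\big)+O\big((t/t_0-1)^2\big).
\end{equation}

Define
\[
A=\one_\Omega|\nabla U-P|^2,\qquad e=A+(\one_\Omega-\one_S)(1-|P|^2),\qquad D=\sum_lw_l^2D_l .
\]
We measure the distance from $\Omega$ to $S$ by the \emph{excess}
\[
X=\int A+\int_{\Omega\sd S}\omega+\|Z\|_2^2+D+V,\qquad \omega=\min\{1,\ |t-1|,\ |t/r-1|\}.
\]
The convergences above and the boundedness of $P$ show that $X\to0$.

Let $\delta>0$ be a sequence with $X\le\delta^2$ and $\delta\to0$, to be specified later. Put $\rho=(r+\delta^{2/n})^{1/2}$, so that $\rho\to0$, $r/\rho\to0$ and $\delta^2/\rho^n\to0$. We split all quantities at the radius $\rho$:
\begin{align*}
\Eout&=\int_{|x|>\rho}e-\sum_l\mu_l\|Z_l\|_2^2,& \Xout&=\int_{|x|>\rho}(A+\omega\one_{\Omega\sd S})+\|Z\|_2^2,\\
\Ein&=\int_{B_\rho}e-2\int_{B_r}U\cdot\dv P,& \Xin&=\int_{B_\rho}(A+\omega\one_{\Omega\sd S}).
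\end{align*}
Multiply \eqref{eq:hadamard} by $w_l^2$, sum over $l$, and add $\int(\one_\Omega-\one_S)+V=0$. This gives the first of the two relations
\begin{equation}\label{eq:total}
\Eout+\Ein+D+V=0,\qquad \Xout+\Xin+D+V=X .
\end{equation}

Away from the two spheres, the excess controls $Z$ directly.

\begin{lemma}\label{lem:bulk}
For $0<a<1/4$ and $t>0$,
\begin{gather}
\|\nabla Z\|_{L^2(S^a)}+\|Z\|_{L^{2^*}(S^a)}\le C_a\delta,\label{eq:bulk1}\\
|\{x\in S^a\setminus\Omega:\ |x|>t\}|\le C_a\delta^2\,(\delta^2/t^n)^{2/(n-2)}.\label{eq:bulk2}
\end{gather}
If $r^n=O(\delta^2)$, then \eqref{eq:bulk1} also holds on $B_{1/2}$, and $\|Z\|_{L^2(B_{2r})}\le Cr\delta$.
\end{lemma}

\begin{proof}
Since $U$ and $\nabla U$ vanish a.e.\ off $\Omega$,
\begin{equation}\label{eq:gradZ}
\nabla Z=\one_\Omega(\nabla U-P)+(\one_\Omega-\one_S)P .
\end{equation}
As $\omega\ge a$ on $S^a$, this bounds $\nabla Z$. The annuli $S^a$ satisfy a cone condition uniformly in $r$, so the Sobolev inequality completes \eqref{eq:bulk1}. On $S^a\setminus\Omega$ we have $|Z|=|\Phi|\ge w_1c_a|x|$, and Chebyshev's inequality gives \eqref{eq:bulk2}. If $r^n=O(\delta^2)$, then $|(\Omega\sd S)\cap B_{1/2}|=O(\delta^2)$, so the same argument applies on $B_{1/2}$. The last assertion follows by H\"older's inequality.
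\end{proof}

\section{The boundary layer}\label{sec:layer}

The next lemma will be used at both spheres, so we consider two settings.
\begin{itemize}
\item In the \emph{outer setting}, put $s=1-|x|$ and $\eps=\delta$.
\item In the \emph{inner setting}, take the weights (B) and replace $\Omega$, $S$, $U$, $\Phi$, $P$ by $\Omega/r$, $S/r$, $U(rx)/r$, $\Phi(rx)/r$, $P(rx)$. Put $s=|x|-1$ and $\eps=\delta r^{-n/2}$, and assume that $\eps\to0$.
\end{itemize}
In both settings the shell lies on the side $s>0$ of $\Sigma$, and
\begin{equation}\label{eq:layerhyp}
\int_{s<1/4}\Big(\one_\Omega|\nabla U-P|^2+\min\{1,|s|\}\one_{\Omega\sd S}\Big)\le\eps^2 .
\end{equation}
The vector $p=P\nabla s$ is uniformly Lipschitz on $\{|s|\le1/4\}$. On $\Sigma$ it converges uniformly to a unit vector $p_\infty(\theta)$, where
\[
p_\infty=(0,\ \sigma_1Y_1,\ \sigma_2Y_2)\quad\text{(outer)},\qquad p_\infty=(\sqrt{1-\beta^2},\ \beta Y_1,\ 0)\quad\text{(inner)}.
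\]

Below, $a$ ranges over a set of full measure of small positive numbers, chosen in the proof. We write $o_*(1)$ for a quantity $F$ with $\lim_{a\to0}\limsup|F|=0$, where the $\limsup$ is taken along the sequence. Likewise $o_*(\eps^j)=\eps^jo_*(1)$.

\begin{lemma}\label{lem:layer}
In either setting, suppose that $Z/\eps$ converges weakly in $H^1_{\rm loc}(\{0<s<1/4\})$ to a function $\zeta\in H^1(\{0<s<1/4\})$. Then $\zeta=fp_\infty$ on $\Sigma$ for a scalar function $f\in L^2(\Sigma)$. Moreover, along a subsequence and for every bounded Lipschitz function $g$,
\begin{gather}
\int_{s<-a}|U|=o(\eps^2),\qquad \int_{s<-a}\nabla U\cdot P=o(\eps^2),\label{eq:L1}\\
\int_{s<a}g\,(\one_\Omega-\one_S)=\eps\int_\Sigma gf+o_*(\eps),\label{eq:L2}\\
\int_{|s|<a}|s|\,\one_{\Omega\sd S}=\frac{\eps^2}2\int_\Sigma f^2+o_*(\eps^2),\label{eq:L3}\\
\int_{s<a}|Z|^2=o_*(\eps^2).\label{eq:L4}
\end{gather}
\end{lemma}

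\begin{proof}
The set $\Gamma=\{s<-a\}$ is a ball or the exterior of a ball. By \eqref{eq:layerhyp}, both $|\Omega\cap\Gamma|$ and $\int_\Gamma|\nabla U|^2$ are at most $C_a\eps^2$. Since $U$ vanishes on $\Gamma$ outside a set of small measure, the Sobolev inequality gives $\|U\|_{L^{2^*}(\Gamma)}\le C_a\eps$. By H\"older's inequality,
\begin{equation}\label{eq:debris}
\int_\Gamma(|U|+|U|^2)\le C_a\eps^{2+2/n}.
\end{equation}
Use $(s,\theta)$ as coordinates near $\Sigma$ and put $\eta(\theta)=|U(-a,\theta)|$. By \eqref{eq:debris} and a diagonal argument, there is a subsequence along which
\[
\int_\Sigma(\eta+\eta^2)=o(\eps^2)\quad\text{for almost every }a.
\]
We use only such $a$. As $P$ and $\dv P$ are uniformly bounded on $\Gamma$, an integration by parts proves \eqref{eq:L1}.

For almost every $\theta$, the function $U(\cdot,\theta)$ is absolutely continuous on $[-a,a]$. Together with its derivative $U'$, it vanishes a.e.\ outside $\Omega_\theta=\{s\in(-a,a):(s,\theta)\in\Omega\}$. Let $d(\theta)$ be its largest zero in $[-a,a]$, with $d=-a$ if there is none. Then $|U(d)|\le\eta$, and $(d,a)\subset\Omega_\theta$ up to a null set. Put
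\[
E(\theta)=\int_{\Omega_\theta}|U'-p|^2\,ds,\qquad \ell(\theta)=|\Omega_\theta\cap(-a,d)| .
\]
Then $\int_\Sigma E\le C\eps^2$. Here and in the rest of the proof, $C$ does not depend on $a$.

We integrate $U'$ over the two parts of the ray. For small $a$ and late terms of the sequence, $p(s)\cdot p(0)\ge1/2$. Integrating $U'\cdot p(0)$ over $(-a,d)$ gives $\ell\le C(\sqrt{\ell E}+\eta)$, and hence
\begin{equation}\label{eq:ell}
\ell\le C(E+\eta).
\end{equation}
Integrating $U'$ over $(d,a)$ and subtracting $\Phi(a)=\int_0^ap\,ds$ gives
\begin{equation}\label{eq:d}
|Z(a)+d\,p(0)|\le C\big(a|d|+\sqrt{aE}+\eta\big).
\end{equation}
By compactness of the trace, $Z(a,\cdot)/\eps\to\zeta(a,\cdot)$ in $L^2(\Sigma)$. So \eqref{eq:d} shows first that $\limsup\|d/\eps\|_{L^2(\Sigma)}\le C$, and then that
\[
\limsup\|\zeta(a,\cdot)+(d/\eps)\,p_\infty\|_{L^2(\Sigma)}\le C\sqrt a .
\]
As $a\to0$, the function $\zeta(a,\cdot)$ tends in $L^2(\Sigma)$ to the trace of $\zeta$. That trace therefore has the form $fp_\infty$, and
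\begin{equation}\label{eq:df}
\|d/\eps+f\|_{L^2(\Sigma)}=o_*(1).
\end{equation}

The set $\Omega_\theta$ consists of $(d,a)$ and a set of measure $\ell$. Thus
\[
\int_{-a}^ag\,(\one_\Omega-\one_S)\,ds=-g(0,\theta)\,d+O(a|d|+\ell),\qquad \int_{-a}^a|s|\,\one_{\Omega\sd S}\,ds=\frac{d^2}2+O(a\ell).
\]
The volume element is $(1+O(a))\,ds\,d\theta$, and $|\Omega\cap\Gamma|=o(\eps)$. So \eqref{eq:L2} and \eqref{eq:L3} follow from \eqref{eq:ell} and \eqref{eq:df}. Finally, \eqref{eq:gradZ} gives
\[
|Z(s)|\le|Z(a)|+C(\sqrt{aE}+|d|+\ell)\qquad\text{for }|s|<a,
\]
and $\ell^2\le2a\ell$. Hence $\limsup\eps^{-2}\int_{|s|<a}|Z|^2\le Ca$. Together with \eqref{eq:debris}, this proves \eqref{eq:L4}.
\end{proof}

\section{The outer sphere}\label{sec:outer}

\subsection{Computations with Bessel functions}

Let $C_m$ be the Gegenbauer polynomial of degree $m$ for $\Sigma$, normalized by $C_m(1)=1$. Then $Y_l(\theta)\cdot Y_l(\theta')=C_l(\theta\cdot\theta')$, and $\Pi_m$ has kernel $d_mC_m(\theta\cdot\theta')/|\Sigma|$. Define $\gamma^l_{m,j}$ by $C_lC_m=\sum_j\gamma^l_{m,j}C_j$. We claim that
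\begin{equation}\label{eq:product}
\|\Pi_j(fY_l)\|^2=\sum_m\gamma^l_{m,j}\|f_m\|^2\qquad\text{for }f\in L^2(\Sigma).
\end{equation}
Indeed, the left side is an $O(n)$-invariant quadratic form in $f$, so it is a combination of the $\|f_m\|^2$. Its trace on the harmonics of degree $m$ is $d_md_j|\Sigma|^{-2}\iint C_mC_lC_j=d_m\gamma^l_{m,j}$. In particular $\gamma^l_{m,j}\ge0$, and evaluation at $1$ gives $\sum_j\gamma^l_{m,j}=1$.

We have $C_1(x)=x$, $C_2(x)=(nx^2-1)/(n-1)$, and
\begin{equation}\label{eq:recurrence}
(2m+n-2)\,xC_m=(m+n-2)\,C_{m+1}+m\,C_{m-1}.
\end{equation}
So only $j=m\pm1$ occur for $l=1$, and only $j=m,m\pm2$ occur for $l=2$. We also read off
\begin{equation}\label{eq:gammas}
\gamma^1_{3,2}=\frac3{n+4},\qquad \gamma^2_{3,3}=\frac{6(n-2)(n+1)}{(n-1)(n+2)(n+6)},\qquad\gamma^2_{5,3}=\frac{20n}{(n-1)(n+6)(n+8)} .
\end{equation}
All three numbers are less than $1/2$ for $n\ge3$. For the second, this is the inequality $n^3-5n^2+16n+12>0$.

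For $l\in\{1,2\}$ and $j\ne l$, put
\[
q_{l,j}=\frac{k_lJ_{\nu+j+1}(k_l)}{J_{\nu+j}(k_l)},\qquad \tau_{l,j}=j-q_{l,j}+n-1 .
\]
The denominator is nonzero, because the eigenspace of $B$ for $k_l^2$ involves only the degree $l$. The number $j-q_{l,j}$ is the logarithmic derivative of $t^{-\nu}J_{\nu+j}(k_lt)$ at $t=1$.

\begin{lemma}\label{lem:bessel}
Let $l\in\{1,2\}$, and let $m=3$ or $m\ge5$. Then $\sum_{j\ne l}\gamma^l_{m,j}\tau_{l,j}>0$.
\end{lemma}

\begin{proof}
For these $m$ we have $\gamma^l_{m,l}=0$, so the sum is an average of numbers $\tau_{l,j}$. We use the following facts from \cite[Ch.~XV]{Watson}: the zeros $\mathrm j_{\alpha,i}$ increase with $\alpha$, and
\[
\frac{kJ_{\alpha+1}(k)}{J_\alpha(k)}=\sum_i\frac{2k^2}{\mathrm j_{\alpha,i}^2-k^2},\qquad \sum_i\mathrm j_{\alpha,i}^{-4}=\frac1{16(\alpha+1)^2(\alpha+2)} .
\]
The first formula shows that $q_{l,j}$ decreases in $j$ for $j>l$, so $\tau_{l,j+1}>\tau_{l,j}+1$ there. The second gives $k_2^2>2(n+4)\sqrt{n/2+3}>4(n+4)$.

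Since $J_{\nu+l}(k_l)=0$, the three-term recurrence yields $q_{l,l-1}=0$, $q_{l,l+1}=n+2l$ and $q_{2,4}=n+6-k_2^2/(n+4)$. Therefore
\[
\tau_{1,2}=-1,\quad\tau_{1,j}>1\ \ (j\ge4);\qquad \tau_{2,1}=n,\quad\tau_{2,3}=-2,\quad\tau_{2,4}>1,\quad\tau_{2,j}>2\ \ (j\ge5).
\]
A negative value enters the average only for $(l,m)=(1,3)$, $(2,3)$ and $(2,5)$. In each of these cases it equals $-l$ and has weight less than $1/2$ by \eqref{eq:gammas}, while the other values exceed $l$.
\end{proof}

\subsection{The outer estimate}

\begin{proposition}\label{prop:outer}
Take either choice of weights, and suppose that $\|Z\|_{L^2(B_{2r})}=o(\delta)$. Then, along a subsequence, $\Eout\ge-o(\delta^2)$. If in addition $\Eout\le o(\delta^2)$, then $\Xout=o(\delta^2)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:bulk} we may assume that $Z/\delta\to\zeta$ weakly in $H^1_{\rm loc}(B\setminus\{0\})$. By \eqref{eq:bulk2},
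\begin{equation}\label{eq:noholes}
|\{\rho<|x|<1-a\}\setminus\Omega|=o(\delta^2).
\end{equation}
Together with \eqref{eq:gradZ}, this gives
\begin{equation}\label{eq:lsc}
\int_B|\nabla\zeta|^2\le\liminf\delta^{-2}\int_{\rho<|x|<1}A .
\end{equation}
So $\zeta\in H^1(B\setminus\{0\})=H^1(B)$, and Lemma \ref{lem:layer} applies in the outer setting. It gives $\zeta_l=\sigma_lfY_l$ on $\Sigma$.

By \eqref{eq:bulk1}, $\int_{2r<|x|<t}|Z|^2\le Ct^2\delta^2$ for $t<1/2$. Combining this with the hypothesis, \eqref{eq:L4} and Rellich's theorem, we find that $Z/\delta\to\zeta\one_B$ in $L^2(\R^n)$.

\smallskip\noindent\emph{The limit equation.}
Let $g\in C_c^\infty(B\setminus\{0\})$. The function $gu_0/\varphi_0$ lies in both $H^1_0(\Omega)$ and $H^1_0(S)$, and it tends to $g$ in $H^1$. We may use it to test the equation
\[
-\Delta Z_l-\mu_lZ_l=w_l(M_l-\mu_lI)u_l .
\]
The right side has $L^2$ norm at most $w_lD_l\le\delta\sqrt{D_l}=o(\delta)$. Hence $(\Delta+k_l^2)\zeta_l=0$ in $B\setminus\{0\}$, and so in $B$. By \eqref{eq:orth}, $\int Z_l\varphi_l^T=o(\delta)$. So the components of $\zeta_l$ are orthogonal to the eigenspace of $B$ for $k_l^2$. Thus $\zeta$ is determined by $f$, and $\zeta_0=0$.

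\smallskip\noindent\emph{The low harmonics of $f$.}
Green's formula against the eigenfunctions of $B$ gives $\Pi_l(fY_l)=0$ for $l=1,2$. The numbers $\gamma^1_{0,1}$, $\gamma^1_{2,1}$ and $\gamma^2_{4,2}$ are positive by \eqref{eq:recurrence}. So \eqref{eq:product} gives $f_0=f_2=f_4=0$. Next, $\int\psi(\one_\Omega-\one_S)=0$ by \eqref{eq:center}. Applying \eqref{eq:L2} and \eqref{eq:noholes}, we obtain $\int_\Sigma\theta f=0$, that is, $f_1=0$.

Separating variables in the limit equation and using \eqref{eq:product}, we get
\[
Q:=\sum_l\int_B\big(|\nabla\zeta_l|^2-k_l^2|\zeta_l|^2\big)+(n-1)\int_\Sigma f^2
=\sum_{l=1}^2\sigma_l^2\sum_m\|f_m\|^2\sum_{j\neq l}\gamma^l_{m,j}\tau_{l,j}.
\]
By Lemma \ref{lem:bessel}, $Q\ge0$, and $Q=0$ only if $f=0$ and $\zeta=0$.

\smallskip\noindent\emph{The energy.}
We evaluate $e$ in three regions. On $\{\rho<|x|<1-a\}$, the integral of $e-A$ is $o(\delta^2)$ by \eqref{eq:noholes}. On $\{|s|<a\}$, \eqref{eq:taylor} gives
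\[
e-A=\big(2(n-1)+O(a)\big)|s|\,\one_{\Omega\sd S},
\]
whose integral is found from \eqref{eq:L3}. On $\{|x|>1+a\}$ we have $e=\one_\Omega(|\nabla U|^2+1)-2\nabla U\cdot P$, and the last term is negligible by \eqref{eq:L1}. Altogether,
\[
\delta^{-2}\Eout=T_a+Q+o_*(1),\qquad 
T_a:=\delta^{-2}\Big(\int_{\rho<|x|<1+a}A+\int_{\Omega\setminus B_{1+a}}(|\nabla U|^2+1)\Big)-\int_B|\nabla\zeta|^2 .
\]
By \eqref{eq:lsc}, $\liminf T_a\ge0$. This proves the first assertion.

If $\Eout\le o(\delta^2)$, then $Q=0$ and $T_a=o_*(1)$. Hence $f=0$ and $\zeta=0$, so $\|Z\|_2=o(\delta)$. The quantity $\delta^2T_a$ now controls $\int_{|x|>\rho}A$ and $|\Omega\setminus B_{1+a}|$. The rest of $\Xout$ is $o_*(\delta^2)$ by \eqref{eq:noholes} and \eqref{eq:L3}.
\end{proof}

\section{The shape of the cavity}\label{sec:cavity}

So far we do not know that $\Omega$ has a cavity at all. We first bound the volume that $\Omega$ can omit near the origin. The proof uses the replacement argument of \cite[Lemma 3.2]{AC}.

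\begin{lemma}\label{lem:capacity}
We have $|B_\rho\setminus\Omega|\le(1+o(1))|B_r|$.
\end{lemma}

\begin{proof}
Write $u=u_0$ and $\lambda=\lambda_1(\Omega)\le\mu_0$. Fix a small $t>0$; the constants below do not depend on it. Let $v$ equal $u$ outside $B_t$ and solve $(\Delta+\lambda)v=0$ in $B_t$, with $v-u\in H^1_0(B_t)$. Then $v\in H^1_0(\Omega\cup B_t)$. Since $u\to\varphi^0_0$ in $H^1$, also $v\to\varphi_0^0$ in $H^1$ and locally uniformly in $B_t$. Put $G=\int|\nabla(v-u)|^2$.

By the maximum principle $v\ge0$, so $v$ is superharmonic in $B_t$. Comparison with the Poisson integral of $u$ gives $v(x)\ge c(t-|x|)/t$ there. On $B_t\setminus\Omega$ we have $v-u=v$. Hardy's inequality therefore gives
\[
G\ge\frac14\int_{B_t}\frac{(v-u)^2}{(t-|x|)^2}\ge ct^{-2}|B_t\setminus\Omega| .
\]
Thus $|\Omega\cup B_t|\le|B|+Ct^2G$. By the Faber--Krahn inequality, $\lambda_1(\Omega\cup B_t)\ge k_0^2-Ct^2G$.

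The form $g\mapsto\int(|\nabla g|^2-\lambda g^2)$ vanishes at $u$, and $v$ is orthogonal to $v-u$ for this form. Hence
\[
(1-Ct^2)G\le\int\big(|\nabla(v-u)|^2-\lambda(v-u)^2\big)=\int\big(\lambda v^2-|\nabla v|^2\big)\le(\mu_0-k_0^2+Ct^2G)\|v\|_2^2 .
\]
Since $\|v\|_2\to1$, we conclude from \eqref{eq:ozawa} that
\[
G\le(1+Ct^2+o(1))\,(n-2)|\Sigma|\,b_0^2\,r^{n-2}.
\]
On the other hand, $v-u\ge b_0-o(1)$ a.e.\ on $B_\rho\setminus\Omega$. If this set has the volume of $B_{r_*}$, Schwarz symmetrization gives $G\ge(b_0-o(1))^2(n-2)|\Sigma|r_*^{n-2}$. Compare the two bounds and let $t\to0$.
\end{proof}

The second and third clusters force this volume to be attained, and they fix the shape and position of the omitted set. The inequality \eqref{eq:polar} below is the standard lower bound for polarization by volume; compare \cite{Schiffer,KM}.

\begin{proposition}\label{prop:cavity}
Along a subsequence, $|(\Omega\sd S)\cap B_{1/2}|=o(r^n)$.
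\end{proposition}

\begin{proof}
Take the weights (A) and $\delta^2=X+r^n$. By Lemma \ref{lem:bulk}, $\|Z\|_{L^2(B_{2r})}\le Cr\delta$, so Proposition \ref{prop:outer} applies. Lemma \ref{lem:capacity} gives $|(\Omega\sd S)\cap B_\rho|\le Cr^n$. Since $U=Z$ and $|\dv P|\le C/r$ in $B_r$,
\[
\Ein=\Xin+O(r^{n/2}\delta).
\]
Suppose that $r^n=o(\delta^2)$ along a subsequence. Then \eqref{eq:total} and Proposition \ref{prop:outer} show that $\Xin$, $D$, $V$ and $\Xout$ are all $o(\delta^2)$. This contradicts the definition of $\delta$. Hence $\delta^2=O(r^n)$, and the same two results give
\begin{equation}\label{eq:Einsmall}
\Ein\le o(r^n).
\end{equation}

Expanding $e$ and integrating by parts in $B_r$, we can rewrite
\begin{equation}\label{eq:Ein}
\Ein=\int_{B_\rho}|\nabla Z|^2-2\int_{\partial B_r}Z\cdot P\theta+|B_r|-|B_\rho\setminus\Omega| .
\end{equation}
On $\partial B_r$ we have $P\theta\to(0,\beta\theta,0)$. By Lemma \ref{lem:bulk}, the functions $Z(ry)/r$ converge weakly in $H^1_{\rm loc}(\R^n)$, and a.e., to a function $Z^\infty\in L^{2^*}$ with $\nabla Z^\infty\in L^2$. Define vector fields on $\R^n$ by
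\[
W_0(y)=y\min\{1,|y|^{-n}\},\qquad W=W_0-\frac n\beta Z^\infty_1 .
\]
By \eqref{eq:profiles}, $w_1u_1(ry)/r\to\frac\beta n(y-W(y))$ for a.e.\ $y$.

Put $K=\{y:W(y)=y\}$ and $K_r=(B_\rho\setminus\Omega)/r$. Almost every $y\notin K$ is eventually outside $K_r$. By \eqref{eq:bulk2}, $|K_r\setminus B_L|\le CL^{-2^*}$ for $L\ge2$. Hence $|K_r\setminus K|\to0$. We may assume that $|K_r|\to\kappa$. Then $\kappa\le|K|$, and $\kappa\le|B|$ by Lemma \ref{lem:capacity}.

The distribution $-\Delta W_0$ is $n\theta$ times surface measure on $\Sigma$. So $\int|\nabla W_0|^2=n^2|B|$, and
\[
\int|\nabla Z_1^\infty|^2-2\beta\int_\Sigma Z_1^\infty\cdot\theta=\frac{\beta^2}{n^2}\int|\nabla W|^2-\beta^2|B| .
\]
Divide \eqref{eq:Ein} by $r^n$, and use \eqref{eq:Einsmall}, lower semicontinuity and compactness of the trace. After rearranging, the result is
\begin{equation}\label{eq:three}
\frac{\beta^2}{n^2}\Big(\int|\nabla W|^2-n^2|K|\Big)+\beta^2(|K|-\kappa)+(1-\beta^2)(|B|-\kappa)\le0 .
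\end{equation}
Since $\dv W=n$ a.e.\ on $K$, Plancherel's theorem gives
\begin{equation}\label{eq:polar}
\int|\nabla W|^2=\int(\dv W)^2+\frac12\int|\nabla W-(\nabla W)^T|^2\ge n^2|K| .
\end{equation}
So all three terms in \eqref{eq:three} are nonnegative, and they vanish. Thus $\kappa=|K|=|B|$, the field $W$ is curl free, and $\dv W=n\one_K$. As $W\in L^{2^*}$, it follows that
\[
W(y)=\frac1{|B|}\int_K\frac{y-y'}{|y-y'|^n}\,dy' .
\]
In particular $W$ is bounded, and therefore so is $K$. The same formula with $B$ in place of $K$ gives $W_0$. Symmetrizing in $y,y'$ and applying the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}, we find
\[
\int_K|y|^2=\int_Ky\cdot W=\frac1{2|B|}\iint_{K\times K}|y-y'|^{2-n}\le\frac1{2|B|}\iint_{B\times B}|y-y'|^{2-n}=\int_B|y|^2 .
\]
Among sets of volume $|B|$, only $B$ minimizes $\int|y|^2$. Hence $K=B$ up to a null set, and $|K_r\sd B|\to0$. Finally, \eqref{eq:noholes} shows that $B_{1/2}\setminus B_\rho$ contributes $o(r^n)$.
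\end{proof}

\section{The inner sphere}\label{sec:inner}

We keep the subsequence of Proposition \ref{prop:cavity}, whose conclusion does not involve the weights. From now on we use the weights (B), for which the shell is critical on both spheres.

\begin{proposition}\label{prop:inner}
Along a subsequence, $\|Z\|_{L^2(B_{2r})}=o(\delta)$ and $\Ein\ge-o(\delta^2)$. If in addition $\Ein\le o(\delta^2)$, then $\Xin=o(\delta^2)$.
\end{proposition}

\begin{proof}
Suppose first that $r^n=O(\delta^2)$. Lemma \ref{lem:bulk} gives $\|Z\|_{L^2(B_{2r})}\le Cr\delta$. By Proposition \ref{prop:cavity}, $|(\Omega\sd S)\cap B_\rho|=o(\delta^2)$, and
\[
\int_{B_r}|U|\,|\dv P|\le Cr^{-1}|\Omega\cap B_r|^{1/2}\|Z\|_{L^2(B_r)}=o(\delta^2).
\]
So $\Ein=\Xin+o(\delta^2)$, which proves the proposition in this case.

Otherwise we may assume that $\eps=\delta r^{-n/2}\to0$. Then \eqref{eq:bulk2} with $t=r$ gives
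\begin{equation}\label{eq:noholes2}
|S^a\setminus\Omega|=o(\delta^2).
\end{equation}
By \eqref{eq:bulk1}, the functions $Z(ry)/(r\eps)$ converge weakly in $H^1_{\rm loc}(\{|y|>1\})$ to a function $\xi$ which lies in $L^{2^*}(\{|y|>2\})$. By \eqref{eq:gradZ} and \eqref{eq:noholes2},
\begin{equation}\label{eq:lsc2}
\int_{|y|>1}|\nabla\xi|^2\le\liminf\delta^{-2}\int_{r<|x|<\rho}A .
\end{equation}
Lemma \ref{lem:layer} applies in the inner setting. It gives $\xi=(\sqrt{1-\beta^2}\,h,\ \beta hY_1,\ 0)$ on $\Sigma$ for some $h\in L^2(\Sigma)$. From \eqref{eq:L4} and \eqref{eq:bulk1} we obtain $\|Z\|_{L^2(B_{2r})}=O(r\delta)$. Since $\dv P=0$ for $3r/4<|x|<r$, \eqref{eq:L1} gives
\begin{equation}\label{eq:divsmall}
\int_{B_r}|U|\,|\dv P|=o(\delta^2).
\end{equation}

\smallskip\noindent\emph{The mean of $h$.}
Let $V_{\rm in}$ and $V_{\rm out}$ be the integrals of $\one_\Omega-\one_S$ over $B_{1/2}$ and over its complement. Multiply \eqref{eq:hadamard} for $l=0$ by $w_0^2$. By \eqref{eq:divsmall} and $X\le\delta^2$,
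\[
\int(\one_\Omega-\one_S)\,w_0^2|P_0|^2=O(\delta^2).
\]
The function $w_0^2|P_0|^2$ equals $w_0^2R_0'(r)^2+O(\omega)$ in $B_{1/2}$, and $w_0^2R_0'(1)^2+O(\omega)$ outside it. Hence
\[
(1-\beta^2+o(1))\,V_{\rm in}+o(1)\,V_{\rm out}=O(\delta^2).
\]
Also $V_{\rm in}+V_{\rm out}=-V=O(\delta^2)$. Therefore $V_{\rm in}=O(\delta^2)=O(r^n\eps^2)$. But \eqref{eq:L2} and \eqref{eq:noholes2} give $V_{\rm in}=r^n\eps\big(\int_\Sigma h+o(1)\big)$. So $h_0=0$.

\smallskip\noindent\emph{The energy.}
The decaying harmonic extension to $\{|y|>1\}$ of a normalized harmonic of degree $j$ has Dirichlet integral $j+n-2$. By \eqref{eq:recurrence}, $\sum_jj\gamma^1_{m,j}=m+(n-2)/(2m+n-2)$. The Dirichlet principle and \eqref{eq:product} now give
\begin{equation}\label{eq:innercoercive}
\int_{|y|>1}|\nabla\xi|^2\ge\sum_{m\ge1}\Big(m+n-2+\frac{\beta^2(n-2)}{2m+n-2}\Big)\|h_m\|^2\ge\Big(n-1+\frac{\beta^2(n-2)}n\Big)\int_\Sigma h^2 .
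\end{equation}

We evaluate $e$ in three regions, as in Proposition \ref{prop:outer}. This time $s=|x|/r-1$, and \eqref{eq:taylor} gives the opposite sign in the layer $\{|s|<a\}$:
\[
e-A=-\big(2(n-1)+O(a)\big)|s|\,\one_{\Omega\sd S}.
\]
Using \eqref{eq:noholes2}, \eqref{eq:L3}, \eqref{eq:L1} and \eqref{eq:divsmall}, we obtain
\[
\delta^{-2}\Ein=T'_a-(n-1)\int_\Sigma h^2+o_*(1),\qquad
T'_a:=\delta^{-2}\Big(\int_{(1-a)r<|x|<\rho}A+\int_{\Omega\cap B_{(1-a)r}}(|\nabla U|^2+1)\Big).
\]
By \eqref{eq:lsc2} and \eqref{eq:innercoercive},
\[
\liminf\delta^{-2}\Ein\ge\frac{\beta^2(n-2)}n\int_\Sigma h^2\ge0 .
\]
If $\Ein\le o(\delta^2)$, then $h=0$ and $T_a'=o_*(1)$. The quantity $\delta^2T'_a$ controls $\int_{B_\rho}A$ and $|\Omega\cap B_{(1-a)r}|$. The rest of $\Xin$ is $o_*(\delta^2)$ by \eqref{eq:noholes2} and \eqref{eq:L3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $X>0$ along a further subsequence, and take $\delta^2=X$. By Propositions \ref{prop:inner} and \ref{prop:outer}, both $\Ein$ and $\Eout$ are at least $-o(\delta^2)$. Since $D,V\ge0$, the first relation in \eqref{eq:total} forces all four of its terms to be $o(\delta^2)$. The two propositions then give $\Xin+\Xout=o(\delta^2)$. By the second relation in \eqref{eq:total}, $X=o(X)$, which is impossible.

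So $X=0$ for some member of the sequence. For this member $|\Omega\sd S|=0$, and $u_0=\varphi_0$ because $w_0>0$. As $\Omega$ is open, it lies in the interior of $\overline S$, which is $S$. The continuous function $\varphi_0$ belongs to $H^1_0(\Omega)$, so it vanishes outside $\Omega$ except on a set of zero capacity. It is positive in $S$, and hence $S\setminus\Omega$ has zero capacity.
\end{proof}

\end{document}
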